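\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\UU}{\mathcal U}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\CC}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\RG}{\mathbf R\Gamma}

\begin{document}
\title{A note on strange duality for Hirzebruch surfaces}
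\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\pi:X\to\PP^1$ be a complex Hirzebruch surface, $f$ a fiber and $\sigma$ a section with $(\sigma^2)=-e\le0$. Given two moduli spaces of sheaves on $X$ whose classes are orthogonal, the locus of pairs whose tensor product has cohomology defines a map from the dual of the space of sections of a determinant line bundle on one space to the space of sections on the other. Le Potier's strange duality conjecture predicts that this map is an isomorphism (cf.\ \cite{Da}, \cite{MO2}).

For curves, the analogous statement is a theorem of Belkale \cite{Be} and Marian and Oprea \cite{MO1}. For rational surfaces, all the results that we know of require one of the ranks to be $0$ or $1$. Danila \cite{Da}, Abe \cite{A}, G\"ottsche and Yuan \cite{GY} and Yuan \cite{Y1}, \cite{Y2} treated cases with one rank $0$. Pairs with a Hilbert scheme were studied in \cite{BGJ} and \cite{J}, and Goller and Lin \cite{GL} proved injectivity for such pairs when the first Chern class is sufficiently positive.

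Here we allow both ranks to be arbitrary positive integers and $e$ to be arbitrary. We take a polarization $H$ close to $f$, so that semi-stable sheaves are trivial on a general fiber up to a twist. For $v=(r,d,n)$ with $r>0$, let $\MM(v)$ be the stack of torsion free sheaves of rank $r$ with $c_1=df$ and $c_2=n$ which are trivial on a general fiber. We fix an integer $k\ge2$ and set $\widetilde F:=F((k-1)\sigma)$. For a second class $w=(s,d',n')$, we set $\mu:=(k-1)\sigma+(d/r+d'/s)f$. We call $v,w$ \emph{orthogonal} if $\chi(E\otimes\widetilde F)=0$ for $E\in\MM(v)$ and $F\in\MM(w)$, that is,
\begin{equation}\label{eq:orth}
\frac nr+\frac{n'}s=k\Bigl((\mu,\sigma)+1+\frac{e(k-1)}2\Bigr).
\end{equation}
Then $\RG(E\otimes\widetilde F)$ defines a theta function $\theta$ on $\MM(v)\times\MM(w)$ and the strange duality map
\[
\mathsf{SD}:H^0(\MM(v),\lambda_w)^\vee\to H^0(\MM(w),\lambda_v).
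\]
Assume that $n,n'>0$ and
\begin{equation}\label{eq:pos}
(\mu,\sigma)>\max\Bigl\{e-2,\ \frac{(e-2)(k+1)}2\Bigr\}.
\end{equation}
Condition \eqref{eq:pos} is automatic for $e=0$, and for $e\le2$ it says that $\mu-K_X$ is ample. We prove that \emph{$\mathsf{SD}$ is an isomorphism whenever $\theta\ne0$} (Theorem \ref{thm:main}). We also prove that $\theta\neq0$ for large $n,n'$. Thus \emph{for any $e,r,s,k$, strange duality holds for all orthogonal pairs with $n,n'$ sufficiently large}, both for the stacks and for the Gieseker moduli spaces (Theorem \ref{thm:large}). Classes of rank $0$ and classes whose slope on $f$ is not an integer are not treated.

We have to show that every section $\gamma$ of $\lambda_v$ is a linear combination of theta functions. In section \ref{sect:power}, we show this for high powers of $\gamma$. In section \ref{sect:large}, we show it after replacing $w$ by $w+m[\OO_f(-k)]$, $m\gg0$. Both steps use the theorem of Derksen and Weyman \cite{DW}, which Yuan \cite{Y2} had applied to strange duality on $\PP^2$. In section \ref{sect:split}, we construct a Frobenius splitting for the enlarged class which is compatible with a degeneration to $\MM(w)$. In section \ref{sect:duality}, we use it to extract a $p$-th root from an extension of $\gamma^p$.

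In rank $1$ our splitting is that of Kumar and Thomsen \cite{KT}; see also \cite{Pe} for splittings of moduli spaces on Poisson surfaces. We define it by taking roots of monomials on a torus, as is done for cluster algebras in \cite{BMRS}. The coordinates on the torus come from the whirls of Lam and Pylyavskyy \cite{LP}.

\section{Preliminaries}

\subsection{Sheaves which are trivial on a general fiber}

We omit $\pi^*$ from the notation, and $\OO(j)$ always comes from $\PP^1$. Tensor products are derived. We set $\UU:=\pi_*\OO_X(\sigma)=\OO\oplus\OO(-e)$. Every $G\in D^b(X)$ fits in the relative Beilinson triangle
\begin{equation}\label{eq:Beil}
B(-\sigma)\to A\to G,\qquad A=\mathbf R\pi_*G,\quad B=\mathbf R\pi_*(G(-\sigma))\otimes\OO(-e).
\end{equation}
Thus $G$ is given by a morphism $B\to A\otimes\UU$ on $\PP^1$. For two such objects we have a triangle
\begin{equation}\label{eq:RHom}
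\mathbf R\Hom(G,G')\to\mathbf R\Hom(A,A')\oplus\mathbf R\Hom(B,B')\to\mathbf R\Hom(B,A'\otimes\UU).
\end{equation}

For a stack of objects $G$ of a fixed class, we define its \emph{excess} $\exc$ as its dimension plus $\chi(G,G)$. Consider objects having a filtration whose factors $G_1,G_2,\dots$ (starting from the subobject) vary in given stacks of excess $\exc_i$. Assume that $\Ext^q(G_j,G_i)=0$ for $i<j$ and $q\ne0,1$. Then the usual count of extensions (cf.\ \cite{DL}) gives
\begin{equation}\label{eq:exc}
\exc\le\sum_i\exc_i+\sum_{i<j}\chi(G_i,G_j).
\end{equation}

Let $\NN(v)$ be the stack of extensions
\begin{equation}\label{eq:N}
0\to V\to E\to T(-\sigma)\to0,
\end{equation}
where $V$ is a vector bundle of rank $r$ and degree $d-n$ on $\PP^1$, and $T$ is a torsion sheaf of length $n$ on $\PP^1$. It is a vector bundle with fiber $\Ext^1(T,V\otimes\UU)$ over the stack of pairs $(V,T)$, so it is smooth and irreducible. By \eqref{eq:Beil}, it is open in the stack of coherent sheaves. Its general member belongs to $\MM(v)$. For $E\in\NN(v)$ and $G$ as in \eqref{eq:Beil}, we have a triangle
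\begin{equation}\label{eq:tri}
\RG(V\otimes A)\to\RG(E\otimes G)\to\RG(T\otimes B(e)).
\end{equation}
Its connecting map is the product of the extension class and $B\to A\otimes\UU$, formed by using $\wedge^2\UU=\OO(-e)$.

\begin{lem}\label{lem:MN}
In any characteristic, $\MM(v)$ is smooth and irreducible of excess $0$, and $\MM(v)\setminus\NN(v)$ has codimension at least $r$.
\end{lem}

\begin{proof}
Restricting to a general fiber, we see that $\Ext^2(E,E)=\Hom(E,E(K_X))^\vee=0$. If $E\notin\NN(v)$, then $R^1\pi_*E\ne0$. Hence there is a surjection $E\to\OO_f(-j)$ with $j\ge2$ for some fiber $f$. We take $j$ maximal and let $E_1$ be the kernel. Then $E_{1|f}$ is an extension of a direct summand of $E_{|f}$ by $\OO_f(-j)$. So $\Ext^2(\OO_f(-j),E_1)=\Hom(E_1,\OO_f(-j-2))^\vee=0$. By \eqref{eq:exc}, the excess of such $E$ is at most $-r(j-1)$. Irreducibility now follows from that of $\NN(v)$.
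\end{proof}

\subsection{Theta functions}

Let $v,w$ be orthogonal. Outside a subset of codimension at least $2$ in $\MM(v)\times\MM(w)$, the sheaves $E$ and $F$ have no common singular point, and $\RG(E\otimes\widetilde F)$ has cohomology only in degrees $0,1$. Hence the inverse of its determinant has a canonical section $\theta$, vanishing where this complex is not acyclic. This line bundle is the exterior product $\lambda_w\boxtimes\lambda_v$ of the determinant line bundles (cf.\ \cite[Chap.\ 8]{HL}, \cite{MO2}). In the same way, $E\in\MM(qv)$ defines $\theta_E\in H^0(\MM(w),\lambda_v^{\otimes q})$ up to a scalar.

\begin{lem}\label{lem:Gies}
Assume that $n>r$ or $r=1$. Let $H=\sigma+cf$ with $c\gg0$, and let $\overline M_H(v)$ be the moduli space of $H$-semi-stable sheaves. Then $\lambda_w$ descends to $\overline M_H(v)$, and $H^0(\overline M_H(v),\lambda_w)=H^0(\MM(v),\lambda_w)$.
\end{lem}

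\begin{proof}
There is no wall between $H$ and $f$ (cf.\ \cite[sect.\ 5.3]{HL}). Hence semi-stable sheaves belong to $\MM(v)$ and their stable factors have classes proportional to $v$. So $\lambda_w$ descends. Moreover $E\in\MM(v)$ is $\mu$-stable unless it is an extension of $E_2$ by $E_1$ with $E_i\in\MM(r_i,d_i,n_i)$ and $d_1/r_1\ge d_2/r_2$. By \eqref{eq:exc}, the codimension of such $E$ is at least
\[
-\chi(E_1,E_2)\ge r_2n_1+r_1n_2-r_1r_2\ge\min\{r_1,r_2\}(n-\max\{r_1,r_2\})\ge2.\qedhere
\]
\end{proof}

\subsection{Semi-invariants of quivers}\label{subsect:quiver}

Let $Q$ be a quiver without oriented cycles. A homomorphism $\varphi:P_1\to P_0$ of projective right $\CC Q$-modules and a representation $M$ give a linear map $M(\varphi):=\varphi\otimes_{\CC Q}M$.

\begin{thm}[\cite{DW}, \cite{IOTW}]\label{thm:DW}
Assume that $P_1,P_0$ have no common direct summand and that $M(\varphi)$ is square for $M\in\Rep(Q,\alpha)$. Consider semi-invariants having the same weight as $\det M(\varphi)$.
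\begin{enumerate}
\item Those on $\Rep(Q,\alpha)$ are spanned by the functions $M\mapsto\det M(\varphi)$.
\item Assume that every indecomposable projective module occurs in $P_1\oplus P_0$ and that some $\varphi$ is injective. Then those on $\Hom(P_1,P_0)$, for the group $\Aut(P_1)\times\Aut(P_0)$, are spanned by the functions $\varphi\mapsto\det M(\varphi)$.
\end{enumerate}
\end{thm}

Statement (2) also follows directly from \cite[Thm.\ 1]{DW}. Indeed, a module with the dimension vector of $P_0/P_1$ has a minimal presentation $P_1\to P_0$ unless a non-square matrix drops rank at some vertex, and this happens in codimension at least $2$.

For integers $l'\le l-e$, the line bundles
\[
L_1:=\OO(l'-1)(-\sigma),\quad L_2:=\OO(l')(-\sigma),\quad L_3:=\OO(l),\quad L_4:=\OO(l+1)
\]
form a full strong exceptional collection. We write $\Lambda:=\End(\oplus_iL_i)=\CC Q/I$, and identify direct sums of the $L_i$ with projective right $\Lambda$-modules. The functor $G\mapsto\oplus_i\RG(L_i\otimes G)[1]$ is an equivalence $D^b(X)\cong D^b(\Lambda)$. We call $G$ a \emph{module} if its image is a $\Lambda$-module $M$. In this case $M(\varphi)$ computes $\RG(\mathrm{Cone}(\varphi)\otimes G)$, so $\det M(\varphi)$ is the corresponding theta function. By reductivity, Theorem \ref{thm:DW} (1) also holds for the closed subscheme $\Rep(\Lambda,\alpha)$ of $\Rep(Q,\alpha)$.

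For a module $G$, we have $A=A^0\oplus A^1[-1]$ and $B=B^0\oplus B^1[-1]$, where $A^i,B^i$ are sheaves and $A^0,B^0$ are locally free. By \eqref{eq:RHom}, $\Ext^3(G,G)$ is a quotient of $\Ext^1(B^0,A^1\otimes\UU)$, and the higher Ext groups vanish. The versal deformation of $G$ is defined by $\ext^2(G,G)$ equations. Hence we get the following.

\begin{lem}\label{lem:lci}
An open substack of modules of excess at most $0$, on which $B^0=0$ or $A^1=0$, is a local complete intersection, and all its components have excess $0$.
\end{lem}

\section{Powers of a section}\label{sect:power}

In this section, $v,w$ are orthogonal, $n>0$, $\theta\neq0$ and \eqref{eq:pos} holds. Let $f_0$ be the fiber over $0\in\PP^1$.

\begin{prop}\label{prop:power}
Let $\gamma\in H^0(\MM(w),\lambda_v)$. For all $q\gg0$, $\gamma^q$ is a linear combination of sections $\theta_E$ such that $E\in\MM(qv)$ is trivial on $f_0$.
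\end{prop}

\subsection{Semi-stable modules}

For a general $E\in\MM(v)$, the bundle $V$ in \eqref{eq:N} is balanced. We choose $l$ so that $V$ is a sum of copies of $L_3$ and $L_4$ in which $L_4$ occurs. We set $P_1:=L_1^{\oplus n}$ and $P_0:=L_2^{\oplus n}\oplus V$. Since $\Ext^1(L_2,V)=0$, the cokernel of a general $\varphi:P_1^{\oplus q}\to P_0^{\oplus q}$ is a general member of $\NN(qv)$. In particular it belongs to $\MM(qv)$ and is trivial on $f_0$.

For a general $F\in\MM(w)$, the objects $A,B$ attached to $\widetilde F$ are vector bundles, and $\theta\ne0$ implies that $H^0(V\otimes A)=0$. Hence $\widetilde F$ is a module, if we take $l'\ll0$. Let $\mathcal Y$ be the stack of modules $G$ of the class of $\widetilde F$ which are semi-stable for the weight defined by $P_1,P_0$. By Theorem \ref{thm:DW} (1), semi-stability means that $\RG(E\otimes G)=0$ for some $q$ and a general $E\in\MM(qv)$. Thus $\mathcal Y$ contains $\widetilde F$ for a general $F$.

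\begin{lem}\label{lem:ss}
Let $G\in\mathcal Y$. Then $A$ is a vector bundle and $B^1$ is a torsion sheaf. Let $B'\subset B^0$ and $A'\subset A$ be subbundles such that $B'$ is mapped to $A'\otimes\UU$. Then the corresponding object $G'$ satisfies $\chi(E\otimes G')\le0$.
\end{lem}

\begin{proof}
We use \eqref{eq:tri} for a general $E\in\MM(qv)$, omitting the twist by $\OO(e)$. Since $G$ is a module, $\RG(T\otimes B)\cong\RG(V^{\oplus q}\otimes A)[1]$ is concentrated in degree $0$. Hence $B^1$ vanishes on the support of $T\ne0$, so it is a torsion sheaf. The isomorphism $H^0(T\otimes B^0)\to H^1(V^{\oplus q}\otimes A)$ factors through $H^1(V^{\oplus q}\otimes A^0)$. Therefore $H^0(A^1(l+1))=0$. Since $G$ is a module, we also have $H^1(A^1(l))=0$. Hence $A^1=0$. Finally $H^0(V\otimes A')=0$ and $H^0(T\otimes B')\to H^1(V^{\oplus q}\otimes A')$ is injective, which proves the inequality.
\end{proof}

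For $G\in D^b(X)$, we define numbers $\rho,a,Y,Z$ by
\[
\operatorname{ch}(G)\exp\bigl(\tfrac drf-\tfrac12K_X\bigr)=\bigl(\rho,\ a(\sigma+\tfrac e2f)+Yf,\ Z\bigr),
\]
and we set $\Delta:=n/r$. Then $a=\rk A$. The Riemann--Roch theorem gives $\chi(E\otimes G)=r(Z-\rho\Delta)$ for $E\in\MM(v)$, and
\begin{equation}\label{eq:RR}
\chi(G_1,G_2)=\rho_1\rho_2+\rho_1(a_2+Y_2+Z_2)-\rho_2(a_1+Y_1-Z_1)-a_1Y_2-a_2Y_1.
\end{equation}
The discriminant $D:=aY-\rho Z$ is invariant under twists, duals and shifts.

\begin{lem}\label{lem:pieces}
\begin{enumerate}
\item Pure one-dimensional sheaves with $c_1=hf$ form a stack of dimension at most $h$.
\item Consider sheaves $G$ such that $\pi_*G$ is torsion free and $G_{|f}\cong\OO_f(j)^{\oplus\rho}$ for a general fiber, where $j\ge0$ and $\rho>0$. Then $D\ge0$. Those whose torsion subsheaf has $c_1=hf$ have excess at most $h-\rho(j+2)h$, and they are torsion free if $h=0$.
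\item Consider sheaves $G$ such that $A,B$ are vector bundles of the same rank $a>0$, and write $c_1(G)=a\sigma+hf$. Those whose support does not contain $\sigma$ have $D\ge0$ and excess at most $0$. Those supported on $\sigma$ and fibers form a stack of dimension at most $ah+h-a$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) After a twist, $A[1]$ and $B[1]$ are torsion sheaves supported at no more than $h$ points. For modules $\tau,\tau'$ of finite length over a discrete valuation ring, $\hom(\tau,\tau')$ is the scalar product of the conjugates of the corresponding partitions. Hence
\begin{equation}\label{eq:CS}
2\hom(\tau,\tau')\le\hom(\tau,\tau)+\hom(\tau',\tau'),
\end{equation}
with equality only if $\tau\cong\tau'$. So the dimension is at most $0$ for a fixed support.

(2) The torsion subsheaf $G_1$ is supported on fibers and $\pi_*G_1=0$. Hence it is pure and $\chi(G_1)\le0$. We set $G_2:=G/G_1$. Then
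\[
c_2(G(-j\sigma))=c_2(G_2(-j\sigma))+(j+1)h-\chi(G_1)\ge0
\]
and $\chi(G_1,G_2)=-\rho((j+2)h-\chi(G_1))$. The claims follow from \eqref{eq:exc}, (1) and Lemma \ref{lem:MN}.

(3) In the first case, the component $B\to A(-e)$ is injective. Hence $h\ge ea$ and $Y=h-ea/2\ge0$. The inclusions $B\subset A(-e)\subset A$ induce surjections $\Ext^1(A,A)\to\Ext^1(B,A(-e))$ and $\Ext^1(B,B)\to\Ext^1(B,A)$. So the excess for fixed $A,B$, which is at most $\ext^1(B,A\otimes\UU)-\ext^1(A,A)-\ext^1(B,B)$, is not positive.

In the second case, let $G_1$ be the maximal subsheaf supported on $\sigma$. It is given by a bundle $A'$ of rank $a$ on $\PP^1$ and a nilpotent map $A'\to A'(-e)\subset A'$. Nilpotent elements have codimension $a$ in $\End(A')$, so the $G_1$ form a stack of dimension at most $-a$. The quotient $G_2$ is as in (1), $\Ext^2(G_2,G_1)=0$ and $\chi(G_2,G_1)=-ah$.
\end{proof}

\subsection{The dimension estimate}

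\begin{lem}\label{lem:estimate}
The members of $\mathcal Y$ which are not of the form $\widetilde F$, $F\in\MM(w)$, have excess at most $-2$.
\end{lem}

\begin{proof}
If $G\in\mathcal Y$ is $\OO_f(k-1)^{\oplus s}$ on a general fiber, then $G$ is a sheaf by Lemma \ref{lem:ss}, and Lemma \ref{lem:pieces} (2) applies. So we assume that this is not the case.

Over the function field of $\PP^1$, $B^0\to A\otimes\UU$ is a pencil of matrices. Kronecker's classification gives a canonical filtration of this pencil, in which $\Ext^1$ from a later factor to an earlier one vanishes. On the generic fiber the factors are, in order,
\begin{itemize}
\item sums of $\OO_f(j-1)[1]$, for $j=0,-1,-2,\dots$;
\item a torsion sheaf supported on $\sigma$, and a torsion sheaf disjoint from $\sigma$;
\item sums of $\OO_f(j-1)$, for $j=\dots,3,2,1$.
\end{itemize}
We extend it to a filtration by subbundles of $B^0$ and $A$, and let $G_1,G_2,\dots$ be the non-zero factors. Together with the last factor $B^1(-\sigma)$, they filter $G$. By \eqref{eq:RHom}, the assumption of \eqref{eq:exc} holds. The last factor has excess $0$, and it contributes $-s(k-1)t$ to \eqref{eq:exc}, where $t$ is the length of $B^1$.

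The type $j=0$ has $A'=0$, so it does not occur, by Lemma \ref{lem:ss} and $n>0$. Hence $a_i>0$ for all $i$. We set
\[
u_i:=\rho_i/a_i,\qquad c_i:=(Z_i-\rho_i\Delta)/a_i,\qquad\delta_i:=D_i/a_i^2.
\]
Then $u_i$ is $1/j$ or $0$ according to the type, and $-1\le u_1\le u_2\le\dots\le1$. By Lemma \ref{lem:ss}, the partial sums of $\sum_ia_ic_i$ are not positive, and the total sum is $0$.

Let $G_o$ be the factor which is generically supported on $\sigma$, if there is one. For $i\ne o$, Lemma \ref{lem:pieces} gives $\delta_i\ge0$ and $\exc_i\le0$; for $\rho_i<0$ we apply it to the sheaf $G_i^\vee(-\sigma)[1]$. For $i<j$, we set $g_{ij}:=u_j-u_i-u_iu_j$. Then $a_ia_jg_{ij}$ is a non-negative integer, and \eqref{eq:RR} becomes
\begin{equation}\label{eq:pair}
\frac{\chi(G_i,G_j)}{a_ia_j}=g_{ij}\bigl(c_i-c_j-1-(u_j-u_i)\Delta\bigr)-(1+u_j)\delta_i-(1-u_i)\delta_j.
\end{equation}
We also set $g_{ii}:=0$ and $g_{ji}:=-g_{ij}$. Since $|u_j|\le1$, $g_{ij}$ is non-increasing in $i$ for each $j$. Hence so is $H_i:=\sum_{j\ne o}a_jg_{ij}$, and summation by parts gives $\sum_ia_ic_iH_i\le0$.

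Assume first that there is no $G_o$. Then $\sum_{i<j}a_ia_jg_{ij}(c_i-c_j)=\sum_ia_ic_iH_i\le0$, and so
\[
\exc\le-\sum_{i<j}a_ia_jg_{ij}\bigl(1+(u_j-u_i)\Delta\bigr).
\]
The mean of the $u_i$ with weights $a_i$ is $1/k$. By our assumption there are $i,j$ with $u_i<1/k<u_j$, and then $g_{ij}>0$. Since $\Delta>0$, we get $\exc<-1$.

Assume next that $G_o$ occurs. We have $a_oc_o=Z_o$ and $H_o=\sum_j\rho_j=s$. So by \eqref{eq:pair}, the pairs not involving $o$ contribute at most $-sZ_o$. We write $c_1(G_o)=a\sigma+hf$, so that $Y_o=h-ea/2$, $h\ge0$ and $1\le a\le\rk B^0=s(k-1)$. We set $S:=\sum_i|\rho_i|$; then $s\le S\le sk$. The invariant $Y$ of $G$ is $esk/2+s((\mu,\sigma)+1-e/2)$, and $\sum_iY_i=Y-t$. By \eqref{eq:RR}, the pairs involving $o$ contribute
\[
sZ_o-S(a+Y_o)-a(Y-t-Y_o)-(sk-a)Y_o.
\]
By Lemma \ref{lem:pieces} (3), $\exc_o\le ah+h-a-2aY_o$. Adding everything, we get
\[
\exc\le-a-a\bigl(s(\mu,\sigma)-\tfrac{e-2}2(s+S)\bigr)-h(S+sk-a-1)-t(s(k-1)-a).
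\]
The first bracket is positive by \eqref{eq:pos}, and the other two are non-negative. Hence $\exc<-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:power}]
By Lemmas \ref{lem:lci} and \ref{lem:estimate}, $\mathcal Y$ is a local complete intersection which is smooth in codimension $1$. Hence it is normal, and the restriction of $\gamma$ to $\mathcal Y\cap\MM(w)$ extends to $\mathcal Y$. Let $R=\oplus_qR_q$ be the ring of semi-invariants on the representation scheme whose weights are the multiples of our weight. Since $R$ is finitely generated,
\[
R_q=H^0(\operatorname{Proj}R,\OO(q))=H^0(\mathcal Y,\lambda_v^{\otimes q})
\]
for all $q\gg0$. By Theorem \ref{thm:DW} (1), $R_q$ is spanned by the $\det M(\varphi)$, and we may restrict to general $\varphi$.
\end{proof}

\section{Adding sheaves on a fiber}\label{sect:large}

We set $w_m:=w+m[\OO_f(-k)]=(s,d'+m,n'+km)$. This class is again orthogonal to $v$. We now use subsection \ref{subsect:quiver} with $l\ll0$ and $l'=l-e$. A general $E\in\MM(v)$ is a module, of a dimension vector $\alpha$ with $\alpha_1=\alpha_2=n$ and $\alpha_4>2n$. For $F\in\MM(w_m)$, we can write $[\widetilde F]=[P_0]-[P_1]$ with
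\[
P_1:=L_1^{\oplus(\beta+N)}\oplus L_3^{\oplus\beta'},\qquad P_0:=L_2^{\oplus\beta}\oplus L_4^{\oplus(\beta'+sk)},\qquad N:=s(k-1).
\]
Here $\beta'$ and $\beta-m$ do not depend on $m$, and $\beta'>0$ since $l\ll0$. We fix such an $l$, take $m$ with $\beta>0$, and set $\mathbb A_m:=\Hom(P_1,P_0)$.

\begin{lem}\label{lem:pres}
In any characteristic, outside a subset of codimension at least $2$, $\varphi\in\mathbb A_m$ is injective with cokernel $\widetilde F$, $F\in\MM(w_m)$. The resulting map to $\MM(w_m)$ is smooth.
\end{lem}

\begin{proof}
The map $\varphi$ has three non-zero blocks $\varphi_{12},\varphi_{14},\varphi_{34}$, where $\varphi_{ij}$ goes from copies of $L_i$ to copies of $L_j$. Its restrictions to two fibers can be prescribed independently, and $L_4\otimes L_1^\vee$ is very ample. On one fiber, a general $\varphi$ is injective with cokernel $\OO_f(k-1)^{\oplus s}$. Hence this fails on a general fiber only in codimension at least $2$.

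Let $x\in X$. The map $\varphi_{34}(x)$ is not injective in codimension $sk+1\ge3$, and $\varphi_{12}(x)$ has a cokernel of dimension $j$ in codimension $j(j+N)$. If $\varphi_{34}(x)$ is injective, then non-injectivity of $\varphi(x)$ imposes $\max\{s-j+1,0\}$ conditions on $\varphi_{14}(x)$. Therefore degeneration at two given points has codimension at least $4$ if they lie on different fibers, and at least $3$ otherwise. So the triples $(\varphi,x,x')$ such that $\varphi$ degenerates at $x\ne x'$ have dimension at most $\dim\mathbb A_m$. It follows that, outside codimension $2$, $\varphi$ degenerates at only finitely many points and has a torsion free cokernel. Smoothness follows from the vanishing of the higher Ext groups among the $L_i$.
\end{proof}

Thus each $\theta_E$, $E\in\MM(v)$, is a semi-invariant polynomial on $\mathbb A_m$ for $\Aut(P_1)\times\Aut(P_0)$. Let $S_m$ be the finite dimensional space of all semi-invariants of this weight.

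\begin{prop}\label{prop:large}
For $m\gg0$, $S_m$ is spanned by the $\theta_E$, where $E$ runs over any dense open substack of $\MM(v)$.
\end{prop}

Let $R_m$ be the space of semi-invariants on the scheme $\Rep(\Lambda,\alpha)$ with the weight defined by $P_1,P_0$. Let $K_m\subset R_m$ be the subspace of those vanishing at a general member of $\MM(v)$.

\begin{lem}\label{lem:K}
$K_m=0$ for $m\gg0$.
\end{lem}

\begin{proof}
The sum $\oplus_mK_m$ is a finitely generated module over the ring of semi-invariants whose weights are the multiples of the one defined by $L_1,L_2$. So it suffices to show that $K_m$ vanishes on the open subscheme $R^\circ$ where some map $L_1\to L_2$ acts invertibly.

For $E\in R^\circ$, we have $B=T[-1]$ with $T$ of length $n$. We write $A^1=A^+\oplus\tau$, where $A^+$ is locally free of rank $\rho$ and $\tau$ has length $t$. Then $\rk A^0=r+\rho$ and $\alpha_4=x+y+t$, where $x:=h^0(A^+(l+1))$ and $y:=h^1(A^0(l+1))$. Since $-\chi(A^1,A^0)=(r+\rho)(t+x-\rho)+\rho y$, we get
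\[
\dim\Aut(A)\ge(r+\rho)^2+\hom(\tau,\tau)+\ext^1(A^1,A^0)\ge r^2+\hom(\tau,\tau)+rt+\rho\alpha_4.
\]
We also have $\hom(B,A\otimes\UU)=2n(r+\rho)+2\hom(T,\tau)$. If we fix the types of $A$ and $B$ and let the points of the support of $T\oplus\tau$ move, then the excess is at most
\[
\rho(2n-\alpha_4)-rt+\sum_{z\in\operatorname{Supp}(T\oplus\tau)}\bigl(1+2\hom(T_z,\tau_z)-\hom(T_z,T_z)-\hom(\tau_z,\tau_z)\bigr).
\]
By \eqref{eq:CS}, the last sum is at most $t$. Hence $R^\circ$ is a local complete intersection by Lemma \ref{lem:lci}. The locus $\rho=t=0$ corresponds to an open substack of $\NN(v)$. So it is smooth and irreducible, and $K_m$ vanishes on it.

There can be other components only if $r=1$. At a general point of such a component, $\rho=0$, $T$ is reduced and $\tau\ne0$ is isomorphic to a direct summand of $T$. At each $z\in\operatorname{Supp}\tau$, the components of $B\to A\otimes\UU$ in $\Hom(T,\tau\otimes\UU)$ and in $\Ext^1(T,A^0\otimes\UU)$ give two independent vectors in the fiber of $\UU$. Hence $\Ext^1(T,T)\oplus\Hom(A^0,\tau)\to\Ext^1(T,\tau\otimes\UU)$ is surjective, and $\Ext^2(E,E)=0$ by \eqref{eq:RHom}. Thus $R^\circ$ is generically smooth, hence reduced.

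For such an $E$ and any $F\in\MM(w_m)$, the sheaf $\mathcal H^1(E\otimes\widetilde F)$ is non-zero of finite length and $H^2(\mathcal H^0(E\otimes\widetilde F))=0$. So $H^1(E\otimes\widetilde F)\ne0$. By Theorem \ref{thm:DW} (1) and Lemma \ref{lem:pres}, all of $R_m$ vanishes on these components. Therefore $K_m$ vanishes on $R^\circ$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
We pull back $\gamma\in S_m$ to the space of maps between the corresponding projective $\CC Q$-modules. The kernel of such a map is a direct summand, so a general one is injective by Lemma \ref{lem:pres}. By Theorem \ref{thm:DW} (2), there is a linear form $\ell$ on the semi-invariants on $\Rep(Q,\alpha)$ of our weight such that
\begin{equation}\label{eq:ell}
\gamma(\varphi\bmod I)=\ell\bigl(M\mapsto\det M(\varphi)\bigr).
\end{equation}
We claim that $\ell$ factors through $R_m$. We use Procesi's device of adding variables \cite{Pr}. Let $Q^+$ be obtained from $Q$ by adding an arrow $y_i$ parallel to each generator $\varrho_i$ of $I$. By reductivity, a semi-invariant in the ideal of $\Rep(\Lambda,\alpha)$ has the form $h(M,\varrho(M))$, where $h(M,y)$ is a semi-invariant on $\Rep(Q^+,\alpha)$ of the same weight with $h(M,0)=0$. By Theorem \ref{thm:DW} (1) for $Q^+$, $h$ is a linear combination of determinants of maps $\varphi(y)$. Since $\varphi(\varrho)\equiv\varphi(0)$ modulo $I$, \eqref{eq:ell} gives $\ell(h(M,\varrho(M)))=\ell(h(M,0))=0$, as claimed.

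By Lemma \ref{lem:K}, every linear form on $R_m$ is a linear combination of evaluations at general members of $\MM(v)$. So \eqref{eq:ell} proves the proposition.
\end{proof}

\section{Construction of a Frobenius splitting}\label{sect:split}

\subsection{Toric coordinates}

In this section, we write $w=(s,d,n)$ with $n>0$, and work over an algebraically closed field $\Bbbk$. Let $z$ be the coordinate of $\PP^1$. We trivialize $\OO(-e)$ on $z\ne\infty$, and let $\eta$ be the resulting coordinate on the fibers.

By a \emph{parabolic bundle} we mean a bundle of rank $s$ on $\PP^1$ with complete flags at $0$ and $\infty$. Let $\ZZ$ be the stack of parabolic bundles $W$ of degree $d-n$ together with distinct points $z_1,\dots,z_n\in\Gm$ and points $[a_i:b_i]\in\PP(W_{z_i}\oplus W_{z_i})$. By adjoining the sections $(a_i+\eta b_i)/(z-z_i)$ to $\pi^*W$, we get a sheaf $F\in\MM(w)$. Thus $\ZZ$ is a bundle of products of two flag varieties over an $\mathfrak S_n$-covering of the open substack of $\MM(w)\cap\NN(w)$ where $T$ is reduced and supported in $\Gm$.

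We set $z=\zeta^s$. Let $W(i,j)$ be the direct image of the line bundle of functions of $\zeta$ having order $\ge i$ at $0$ and degree $\le j$ at $\infty$, with the flags given by the order and the degree. Up to isomorphism, it depends only on $j-i$. Its automorphism group is the torus $\mathbb D=\Gm^{\mathbb Z/s}$, acting by $\zeta^h\mapsto x_h\zeta^h$. The flag preserving homomorphisms $W(i,j)\to W(i,j+1)$ are the maps $\zeta^h\mapsto x_h\zeta^h+x'_h\zeta^{h+1}$. They are invertible at $0$ and $\infty$ if and only if $x,x'\in\mathbb D$. An automorphism of the target then reduces them uniquely to
\[
M_x:\zeta^h\mapsto x_h\zeta^h+\zeta^{h+1}.
\]
A direct computation shows that
\begin{equation}\label{eq:whirl}
M_x(\psi(x))=z-z(x),\qquad z(x):=\prod_{h}(-x_h),\quad\psi(x):=\sum_{j=0}^{s-1}\zeta^j\prod_{h=j+1}^{s-1}(-x_h).
\end{equation}
So $M_x^{-1}W(i,j+1)$ is obtained from $W(i,j)$ by adjoining $\psi(x)/(z-z(x))$ at $z(x)$. The map $x\mapsto(z(x),[\psi(x)])$ identifies $\mathbb D$ with the open torus of $\Gm\times\PP^{s-1}$.

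Let $\TT_n$ be the torus of $(x^i,y^i,t_i)_{1\le i\le n}\in(\mathbb D\times\mathbb D\times\Gm)^n$ such that $z(x^i)=z(y^i)$. We set
\begin{equation}\label{eq:chart}
z_i:=z(x^i),\quad a_i:=M_{x^1}^{-1}\cdots M_{x^{i-1}}^{-1}\psi(x^i),\quad b_i:=t_iM_{y^1}^{-1}\cdots M_{y^{i-1}}^{-1}\psi(y^i),
\end{equation}
where $a_i,b_i\in\Bbbk[\zeta]/(\zeta^s-z_i)$. Adjoining successively the $a_i/(z-z_i)$, or the $b_i/(z-z_i)$, gives two chains
\begin{equation}\label{eq:chains}
W\subset W_1\subset\dots\subset W_n,\qquad W\subset W_1'\subset\dots\subset W_n'.
\end{equation}
Formula \eqref{eq:chart} parametrizes the open substack of $\ZZ$ on which all these bundles are of the form $W(i,j)$. The group $\Aut(W)=\mathbb D$ acts on $\TT_n$ by translations, with the scalars as kernel. Hence the function field of $\ZZ$ is that of the torus $\TT_n/\mathbb D$, and $\Bbbk(\MM(w))\subset\Bbbk(\TT_n)$. Let $\Omega$ be the wedge product of the logarithmic differentials of a basis of characters of $\TT_n/\mathbb D$.

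\subsection{The splitting}

Assume that $\Bbbk$ has characteristic $p>2$. Let $\Phi$ be the additive map of $\Bbbk(\TT_n)$ such that $\Phi(g^ph)=g\Phi(h)$, $\Phi(1)=1$, and $\Phi$ kills the characters which are not $p$-th powers. On the subfield $\Bbbk(\ZZ)$ we have $\Phi(g)\Omega=C(g\Omega)$, where $C$ is the Cartier operator (cf.\ \cite[sect.\ 1.3]{BK}).

\begin{prop}\label{prop:split}
Assume that $n\ge s+4$. Let $\theta_0\ne0$ be a section of a line bundle on $\MM(w)$, and let $g\in\Bbbk(\MM(w))$ be such that $g\theta_0^p$ is regular. Then $\Phi(g)\in\Bbbk(\MM(w))$ and $\Phi(g)\theta_0$ is regular.
\end{prop}

We first compute the divisor of $\Omega$. Let $\mathcal P$ be the smooth stack of parabolic bundles of a given degree. By the Birkhoff decomposition, its members are sums of parabolic line bundles and are indexed by the affine symmetric group, with codimension equal to length. The open point is $W(i,j)$. Its complement $\partial$ has $s$ components if $s\ge2$, and is empty if $s=1$.

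Let $\mathcal C$ be the smooth stack of pairs of chains \eqref{eq:chains} whose $i$-th steps both have cokernel $\Bbbk_{z_i}$, where the $z_i\in\Gm$ may coincide. Its open part, on which all the bundles are generic, is a quotient stack of a torus by a torus. So it carries an invariant volume form $\omega_{\mathcal C}$. We use the same notation for the other stacks with such an open part.

\begin{lem}\label{lem:form}
$\operatorname{div}\omega_{\mathcal C}=-\partial(W_n)-\partial(W_n')$, where $\partial(\cdot)$ denotes the pull-back of $\partial$.
\end{lem}

\begin{proof}
Two different summands $L,L'$ of a parabolic bundle satisfy $\chi(L,L')=-\chi(L',L)$, and their parabolic Hom sheaves are line bundles. So at a general point of $\partial$, $\Ext^1(W,W)$ is a line with a non-zero weight $-\alpha$ for the maximal torus of $\Aut(W)$, and $\End(W)$ is the sum of the Lie algebra of this torus and a line of weight $\alpha$. The canonical bundle has weight $2\alpha$ there, while an equation of $\partial$ has weight $\alpha$. Hence $\operatorname{div}\omega_{\mathcal P}=-2\partial$.

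Let $\mathcal H$ be the stack of inclusions $W\subset W'$ of colength one at a point of $\Gm$. It is a $\PP^{s-1}$-bundle over $\mathcal P\times\Gm$ in two ways. By \eqref{eq:whirl}, over a generic $W$ the divisor $\partial(W')$ is the union of the coordinate hyperplanes, and these account for all its components. So $\omega_{\mathcal H}$ has simple poles along $\partial(W')$. By duality the same holds along $\partial(W)$.

Now $\mathcal C$ is a fiber product of $2n$ copies of $\mathcal H$ over copies of $\mathcal P$ and $\Gm$. Each bundle other than $W_n,W_n'$ occurs in two copies of $\mathcal H$, and so it contributes $-\partial-\partial+2\partial=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:split}]
Over a point of codimension at most $1$ in $\mathcal P$, we have $\dim\Aut(W)/\Gm\le s$. So $n-2$ of the data $(z_i,[a_i:b_i])$ have only scalar automorphisms outside codimension $n-2-s\ge2$. Hence each divisor considered below is a divisor on a smooth model of $\Bbbk(\ZZ)$. The operator $C$ preserves regular forms and forms with a simple pole along a divisor. Therefore $\Phi(g)\theta_0$ is regular along every such divisor on which $\Omega$ has order $0$ or $-1$.

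Where all $a_i,b_i$ are non-zero, $\ZZ$ is a $\Gm^n$-torsor over an open substack of $\mathcal C$, and $\Omega$ is $\omega_{\mathcal C}\wedge\bigwedge_id\log t_i$ up to a constant. The complement has codimension at least $2$ if $s\ge2$. If $s=1$, then $\Omega=\pm\bigwedge_i(d\log z_i\wedge d\log(b_i/a_i))$. So by Lemma \ref{lem:form}, $\Omega$ has no zeros and only simple poles on $\ZZ$, and its divisor is $\mathfrak S_n$-invariant. Hence $\Phi(g)\theta_0$ is regular on $\ZZ$. In particular it is constant along the flag varieties.

A permutation multiplies $\Omega$ by a unit $h$ on $\ZZ$. Since the $[a_i:b_i]$ vary in projective spaces and $\mathcal P$ has a dense point, $h$ depends only on the $z_i$. For fixed $z_i$, both $\Omega/\bigwedge_id\log z_i$ and its transform are wedge products of logarithmic differentials, so they are fixed by $C$. Hence $h$ takes values in $\mathbb F_p$, and is a constant. Thus $\Phi$ commutes with $\mathfrak S_n$. We conclude that $\Phi(g)\in\Bbbk(\MM(w))$, and that $\Phi(g)\theta_0$ is regular on the image of $\ZZ$. By Lemma \ref{lem:MN}, only the following divisors of $\MM(w)$ remain.

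(i) \emph{$T$ meets $0$ or $\infty$.} We allow $z_n$ to be $0$ or $\infty$, keeping the flags in $W$. Near these values, $(z_n,[a_n:b_n])$ is a point of $\PP(W_{n-1}\oplus W_{n-1}'(-e))$. For generic $W_{n-1},W_{n-1}'$, this is a toric variety whose open torus has the coordinates $(x^n,y^n,t_n)$. Hence $\Omega$ has simple poles along $z_n=0$ and $z_n=\infty$.

(ii) \emph{$T$ is not reduced.} Consider the open substack of $\mathcal C$ on which $W_n/W$ and $W_n'/W$ are cyclic, and the torsor $\ZZ'$ of isomorphisms between them. It is the base change by $\Gm^n\to S^n\Gm$ of an open substack of the flag bundle over $\NN(w)$, and this open substack meets our divisor. The structure group consists of the units $u$ of $\Bbbk[z]/\prod_i(z-z_i)$, and $\bigwedge_id\log u(z_i)$ is $\prod_{i<j}(z_j-z_i)$ times a nowhere vanishing relative form. So by Lemma \ref{lem:form}, $\Omega$ has a simple zero along $z_i=z_j$ in $\ZZ'$. Let $h$ be a local equation of $\theta_0$ on $\MM(w)$. Then $\Phi(g)h\,\Omega=C(gh^p\Omega)$ is regular, so $\Phi(g)h$ has order at least $-1$ along $z_i=z_j$. This order is even, since the function comes from $\MM(w)$. Hence it is non-negative.

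(iii) \emph{$s=1$ and two points lie on a fiber.} By the formula for $\Omega$ given above, it has order $0$ there.
\end{proof}

\subsection{A degeneration}

We return to $\Bbbk=\CC$. The classes $w$ and $w_1$ have charts $\TT_n$ and $\TT_{n+k}$. We regard $\CC(\TT_n)$ as a subfield of $\CC(\TT_{n+k})$ by using the first $n$ blocks of coordinates. Let $\nu_1$ be the order in $\varepsilon$ after the substitution $(x^i,y^i)\mapsto(\varepsilon x^i,\varepsilon y^i)$, $i>n$. This is a monomial valuation which is trivial on $\CC(\TT_n)$.

\begin{lem}\label{lem:limit}
Let $v$ be orthogonal to $w$. Let $E_0\in\MM(v)$ and $E\in\MM(qv)$ be trivial on $f_0$, and assume that $\theta_{E_0}\ne0$ on $\MM(w)$. Then $\theta_{E_0}\ne0$ on $\MM(w_1)$. If $\vartheta,\vartheta'$ denote the ratio $\theta_E/\theta_{E_0}^q$ on $\MM(w),\MM(w_1)$ respectively, then $\nu_1(\vartheta'-c\vartheta)>0$ for some $c\in\CC^\times$.
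\end{lem}

\begin{proof}
We work over the field $K:=\CC(\TT_{n+k})$. Let $F$ be the sheaf defined by $W=W(0,j_0)$ and the first $n$ blocks, where $\deg W=d-n$. Let $F_\varepsilon$ be the sheaf over $K(\varepsilon)$ defined by $W(k-1,j_0)$ and all the blocks, after the substitution. It has class $w_1$. As in \cite{La}, the sections of $F_\varepsilon$ which are regular sections of $\pi^*W$ at the generic point of $\varepsilon=0$ form a flat extension over $K[\varepsilon]_{(\varepsilon)}$ with torsion free special fiber $F'$. Clearly $F'=F$ outside $f_0$. We claim that $F\subset F'$. Near $f_0$, $F'$ contains $\zeta^j$ for $j\ge k-1$, so we have to find $\zeta^j$ for $0\le j\le k-2$.

We set $\xi:=\zeta/\varepsilon$. Then $M_x\xi^h=x_h\xi^h+\varepsilon\xi^{h+1}$ and $M_{\varepsilon x}\xi^h=\varepsilon(x_h\xi^h+\xi^{h+1})$. So by \eqref{eq:chart}, the sections adjoined for $i>n$ can be taken to be
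\[
R_i=\frac{\bar a_i(\xi)+\eta\bar b_i(\xi)}{\xi^s-z(x^i)},
\]
where $\bar a_i,\bar b_i$ are linear combinations of $\xi^{k-1},\dots,\xi^{k+s-2}$ with coefficients regular at $\varepsilon=0$. At $\varepsilon=0$ they are given by the chart $\TT_k$, followed by diagonal matrices depending on the first $n$ blocks. Hence the data $(z(x^i),[\bar a_i:\bar b_i])$ are generic there.

We expand $R_i=\sum_{j\le k-2}m_{ji}(\eta)\xi^j$ at $\xi=\infty$. For generic data, the $(k-1)\times k$ pencil $(m_{ji}(\eta))_{j\ge0}$ has rank $k-1$ for every $\eta\in\PP^1$. Indeed this holds for $R_i=(\eta-\eta_i)\xi^{k-1}/(\xi-\xi_i)$ with distinct $\eta_i$ and distinct non-zero $\xi_i$, by Vandermonde's formula. So for $0\le j\le k-2$, locally along $f_0$, some combination $R$ of the $R_i$ with regular coefficients has leading term $\xi^j$. Then $R=P(\xi)/\prod_{i>n}(\xi^s-z(x^i))$, where $P$ is monic of degree $j+sk$ with regular coefficients. Hence $\varepsilon^jR$ specializes to $\zeta^j$, which proves the claim.

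Since $F$ is locally free near $f_0$ and $F'$ is torsion free, $F'/F$ is pure. Comparing Chern classes, we get
\[
0\to\widetilde F\to\widetilde{F'}\to\OO_{f_0}(-1)\to0.
\]
Theta functions are multiplicative in exact sequences, and the tensor products of $\OO_{f_0}(-1)$ with $E$ and $E_0$ are acyclic. The lemma follows.
\end{proof}

\section{Strange duality}\label{sect:duality}

\subsection{The isomorphism}

We return to the notation $v=(r,d,n)$, $w=(s,d',n')$.

\begin{thm}\label{thm:main}
Let $v,w$ be orthogonal classes with $r,s,n,n'>0$ which satisfy \eqref{eq:pos}. If $\theta\ne0$, then both spaces of sections are finite dimensional and $\mathsf{SD}$ is an isomorphism. If moreover $n>r$ and $n'>s$, then
\[
H^0(\overline M_H(v),\lambda_w)^\vee\to H^0(\overline M_H(w),\lambda_v)
\]
is an isomorphism for $H=\sigma+cf$, $c\gg0$.
\end{thm}

\begin{proof}
The assumptions are symmetric in $v$ and $w$. So by Lemma \ref{lem:Gies}, it suffices to show that finitely many $\theta_E$ span $H^0(\MM(w),\lambda_v)$.

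We choose $E_0\in\MM(v)$ which is trivial on $f_0$ and has $\theta_{E_0}\ne0$. We fix $m$ such that $n'+km\ge s+4$ and Proposition \ref{prop:large} holds. Let $\theta_{E_1},\dots,\theta_{E_h}$ be a basis of $S_m$ with the $E_i$ trivial on $f_0$. Let $\vartheta_i,\vartheta_i'$ be the ratio $\theta_{E_i}/\theta_{E_0}$ on $\MM(w),\MM(w_m)$ respectively.

Let $\nu_j$ be the valuation of Lemma \ref{lem:limit} for the step from $w_{j-1}$ to $w_j$. Let $\nu$ be the monomial valuation of $\CC(\TT_{n'+km})$ which sends a character to $(\nu_m,\dots,\nu_1)\in\mathbb Z^m$, with the lexicographic order. It is trivial on $\CC(\TT_{n'})$. Applying Lemma \ref{lem:limit} $m$ times and rescaling, we may assume that $\nu(\vartheta_i'-\vartheta_i)>0$.

Let $\gamma\in H^0(\MM(w),\lambda_v)$ and set $g:=\gamma/\theta_{E_0}$. By Proposition \ref{prop:power} and Lemma \ref{lem:limit}, there is $q_0$ such that for each $q\ge q_0$, there is $g_q\in\CC(\MM(w_m))$ with the following property:
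\begin{equation}\label{eq:gq}
g_q\theta_{E_0}^q\text{ is a linear combination of theta functions, and }\nu(g_q-g^q)>0.
\end{equation}
We keep only the $g_q$ with $q_0\le q<2q_0$. The finitely many sheaves and rational functions chosen so far are defined over a finitely generated subring $R\subset\CC$. After localizing $R$, their properties are preserved by every homomorphism $R\to\Bbbk$ to the algebraic closure of a finite field, whose characteristic $p$ we may assume to exceed $q_0+2$. Since $S_m$ is defined by a finite system of linear equations, we may also assume that the $\theta_{E_i}$ span the corresponding space over $\Bbbk$.

Over $\Bbbk$, a suitable product $g_p$ of the $g_q$ satisfies \eqref{eq:gq} with $q=p$. By Proposition \ref{prop:split}, $\Phi(g_p)\theta_{E_0}$ is a regular section on $\MM(w_m)$. By Lemma \ref{lem:pres}, it defines a semi-invariant polynomial on $\mathbb A_m$, which determines it. Hence
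\[
\Phi(g_p)=\sum_ib_i\vartheta_i',\qquad b_i\in\Bbbk.
\]
We have $p\,\nu(\Phi(u))\ge\nu(u)$ for a Laurent polynomial $u$. The same follows for all $u$, by writing $u$ with a $p$-th power as denominator. Since $\Phi(g^p)=g$, we get $\nu(\Phi(g_p)-g)>0$. Thus $g-\sum_ib_i\vartheta_i\in\Bbbk(\TT_{n'})$ has positive valuation, so it is zero.

Therefore $g$ is a linear combination of $\vartheta_1,\dots,\vartheta_h$ at every closed point of $\operatorname{Spec}R$. After clearing denominators, this is an equality between the ranks of two matrices over $R$. Hence it also holds over $\CC$.
\end{proof}

\subsection{Non-vanishing of the theta function}

\begin{ex}
Assume that $r$ divides $d$ and $n$, and that $s$ divides $d'$. Then $s$ divides $n'$ by \eqref{eq:orth}. Under \eqref{eq:pos}, the line bundle $\OO_X(\mu)$ has no higher cohomology, and $h^0(\OO_X(\mu))=n/r+n'/s$. Let $Z,Z'$ be general sets of $n/r$ and $n'/s$ points. Then $\theta$ does not vanish at $E=I_Z(d/r)^{\oplus r}$, $F=I_{Z'}(d'/s)^{\oplus s}$. So strange duality holds for all such pairs with $n,n'>0$.
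\end{ex}

\begin{lem}\label{lem:nonvanish}
Let $v,w$ be orthogonal and $n\ge rk$. Then $\theta\ne0$ on $\MM(v)\times\MM(w_m)$ for all $m\gg0$.
\end{lem}

\begin{proof}
Let $V$ be the balanced bundle in \eqref{eq:N}. Let $A=\oplus_{j=1}^{sk}\OO(c_j)$ and $B$ be the balanced bundles in the classes attached to $\widetilde F$, $F\in\MM(w_m)$. Then $A$ does not depend on $m$, while $\rk B=N=s(k-1)$ and $\deg B\to-\infty$. As in Lemma \ref{lem:pres}, a general map $B\to A\otimes\UU$ defines a member of $\MM(w_m)$.

The integers $n_j:=-\chi(V(c_j))$ differ by at most $r$, and their sum is $nN$ by \eqref{eq:tri}. Since $n\ge rk$, we have $0\le n_j\le n$. By filling cyclically, we find subsets $I_j\subset\{1,\dots,n\}$ with $|I_j|=n_j$ such that each $i$ lies in exactly $N$ of them. We define $E$ by general points $z_i$ and extension classes $(a_i,0)$, with general $a_i\in V_{z_i}$. For $m\gg0$, we can choose $B\to A(-e)$ so that it maps $B_{z_i}$ isomorphically onto the sum of the summands indexed by the $j$ with $i\in I_j$.

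The connecting map of \eqref{eq:tri} is then the direct sum of the maps $\CC^{I_j}\to H^1(V(c_j))$ defined by the $a_i$. The target has dimension $n_j$, and by Serre duality it is spanned by the classes of pairs $(z,a)$, $a\in V_z$. So these maps are isomorphisms. Since acyclicity is an open condition, $\theta\ne0$.
\end{proof}

\begin{thm}\label{thm:large}
Given $e\ge0$, $r,s\ge1$ and $k\ge2$, there is $n_0$ such that $\mathsf{SD}$ is an isomorphism for all orthogonal $v,w$ with $n,n'\ge n_0$. The same holds for $\overline M_H(v)$ and $\overline M_H(w)$, where $H=\sigma+cf$ and $c$ is large in terms of $v,w$.
\end{thm}

\begin{proof}
For large $n_0$, \eqref{eq:pos} follows from \eqref{eq:orth}. So by Theorem \ref{thm:main}, it remains to show that $\theta\ne0$. By Lemma \ref{lem:limit} with the two classes exchanged, it suffices to do so after replacing $v$ by $(r,d-j,n-kj)$, $j\ge0$. Thus we may assume that $rk\le n<rk+k$. Twisting $E$ and $F$ by opposite multiples of $f$, we may also assume that $0\le d<r$. There are only finitely many such $v$. For each of them, \eqref{eq:orth} shows that the orthogonal classes of rank $s$ lie in a single sequence $w_m$. Hence the assertion follows from Lemma \ref{lem:nonvanish}.
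\end{proof}

\begin{thebibliography}{BMRS}
\bibitem[A]{A} Abe, T., \emph{Deformation of rank 2 quasi-bundles and some strange dualities for rational surfaces}, Duke Math. J. 155 (2010).
\bibitem[Be]{Be} Belkale, P., \emph{The strange duality conjecture for generic curves}, J. Amer. Math. Soc. 21 (2008).
\bibitem[BMRS]{BMRS} Benito, A., Muller, G., Rajchgot, J., Smith, K. E., \emph{Singularities of locally acyclic cluster algebras}, Algebra Number Theory 9 (2015).
\bibitem[BGJ]{BGJ} Bertram, A., Goller, T., Johnson, D., \emph{Le Potier's strange duality, quot schemes, and multiple point formulas for del Pezzo surfaces}, arXiv:1610.04185.
\bibitem[BK]{BK} Brion, M., Kumar, S., \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser, 2005.
\bibitem[Da]{Da} Danila, G., \emph{R\'esultats sur la conjecture de dualit\'e \'etrange sur le plan projectif}, Bull. Soc. Math. France 130 (2002).
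\bibitem[DW]{DW} Derksen, H., Weyman, J., \emph{Semi-invariants of quivers and saturation for Littlewood--Richardson coefficients}, J. Amer. Math. Soc. 13 (2000).
\bibitem[DL]{DL} Dr\'ezet, J.-M., Le Potier, J., \emph{Fibr\'es stables et fibr\'es exceptionnels sur $\PP_2$}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985).
\bibitem[GL]{GL} Goller, T., Lin, Y., \emph{Gaeta resolutions and strange duality over rational surfaces}, arXiv:2205.14827.
\bibitem[GY]{GY} G\"ottsche, L., Yuan, Y., \emph{Generating functions for K-theoretic Donaldson invariants and Le Potier's strange duality}, arXiv:1512.06648.
\bibitem[HL]{HL} Huybrechts, D., Lehn, M., \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem[IOTW]{IOTW} Igusa, K., Orr, K., Todorov, G., Weyman, J., \emph{Cluster complexes via semi-invariants}, Compos. Math. 145 (2009).
\bibitem[J]{J} Johnson, D., \emph{Representations in strange duality: Hilbert schemes paired with higher rank spaces}, arXiv:1911.10962.
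\bibitem[KT]{KT} Kumar, S., Thomsen, J. F., \emph{Frobenius splitting of Hilbert schemes of points on surfaces}, Math. Ann. 319 (2001).
\bibitem[LP]{LP} Lam, T., Pylyavskyy, P., \emph{Total positivity in loop groups, I: Whirls and curls}, Adv. Math. 230 (2012).
\bibitem[La]{La} Langton, S., \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).
\bibitem[MO1]{MO1} Marian, A., Oprea, D., \emph{The level-rank duality for non-abelian theta functions}, Invent. Math. 168 (2007).
\bibitem[MO2]{MO2} Marian, A., Oprea, D., \emph{A tour of theta dualities on moduli spaces of sheaves}, Contemp. Math. 465 (2008).
\bibitem[Pe]{Pe} Peng, J., \emph{Leafrians, Frobenius splittings, and moduli spaces over Poisson surfaces}, arXiv:2610.31619.
\bibitem[Pr]{Pr} Procesi, C., \emph{A formal inverse to the Cayley--Hamilton theorem}, J. Algebra 107 (1987).
\bibitem[Y1]{Y1} Yuan, Y., \emph{Strange duality on rational surfaces II: higher rank cases}, arXiv:1703.06665.
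\bibitem[Y2]{Y2} Yuan, Y., \emph{Strange duality on $\PP^2$ via quiver representations}, arXiv:1807.09172.
\end{thebibliography}
\end{document}
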